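# Charge formulas for classical nilpotent orbit closures and for the $t$-weight multiplicities of $SO_{2n+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a manifestly non-negative tableau formula for the graded multiplicities in the coordinate ring of every nilpotent orbit closure of $O_m$ and $Sp_m$. We also give such a formula for Lusztig's $t$-weight multiplicities of $SO_{2n+1}$, for all dominant weights. This was the last classical case without one.

## 1. Introduction

Lusztig's $t$-weight multiplicity is
$$K_{\lambda\mu}(t)=\sum_{w\in W}\operatorname{sgn}(w)\,[e^{w(\lambda+\rho)-\mu-\rho}]\prod_{\alpha>0}(1-te^\alpha)^{-1}.$$
At weight zero it records the generalized exponents, that is, the degrees in which $V_\lambda$ occurs in the coordinate ring of the nilpotent cone. The main theorem of Ion [I1] computes these for the first layer representations of $SL_n$. In its explicit form [I1, Theorem 3] it says that, for $\lambda\vdash n$,
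$$K_{\lambda,(1^n)}(t)=\sum_{T\in \mathrm{SYT}(\lambda)}t^{\operatorname{ht}(T)},\qquad \operatorname{ht}(T)=\sum_{i<n,\ i\notin\operatorname{Des}(T)}(n-i).\tag{1}$$
That paper points to two wider problems.

**Problem I: a non-negative formula for all $K_{\lambda\mu}(t)$.** The best previous results are these.

- Type $A$ is due to Lascoux and Schützenberger [LS].
- Weight zero is due to Lecouvey and Lenart [LL] in type $C$, and to Jang and Kwon [JK] in types $B$ and $D$.
- Choi, Kim and Lee [CKL] treated all weights in type $C$ and the spin weights in type $B$.
- Gerber, Ion, Lecouvey and Lenart [GILL] treated all weights in types $C$ and $D$. For integer weights in type $B$ they compute a different polynomial, with unequal parameters $(-q,q^2)$.

The integer weights of type $B$, which are the weights of $SO_{2n+1}$, therefore remained open.

**Problem II: the graded module structure of $\mathbb C[\overline{\mathcal O}]$ for all nilpotent orbits $\mathcal O$** [I1, §1.6]. Type $A$ is due to Shimozono and Weyman [SW] and Shimozono [Sh]. In the other classical types, non-negative formulas are known for the regular orbit [LL, JK] and for special families such as spherical orbits. For general orbits there are Molien–Weyl integrals [HK] and ungraded character formulas [BW], but to my knowledge no non-negative graded rule.

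**What is new.** Theorem A solves Problem II for all orbits of $O_m$ and $Sp_m$, including those with non-normal closure. Theorem B solves Problem I for $SO_{2n+1}$. They contain the formula of [LL] and formula (1), with the same statistics (§7). Exceptional types are not treated. For a very even partition, the $O_m$-orbit in Theorem A is the union of two $SO_m$-orbits.

The proofs rest on one observation. Under skew Howe duality, each step of the Kraft–Procesi construction becomes a Demazure operator of type $A^{(2)}_{2g-1}$. Describing iterated Demazure crystals by catabolism follows the type $A$ work of Blasiak, Morse and Pun [BMP].

## 2. Statement of the results

Fix an even integer $g\ge4$. Put $G^+_m=O_m(\mathbb C)$ and, for even $m$, $G_m^-=Sp_m(\mathbb C)$. We write $\sigma$ for the sign. The irreducible modules $V_\lambda$ are indexed by partitions with $\lambda_1'+\lambda_2'\le m$ if $\sigma=+$, and with $\lambda'_1\le m/2$ if $\sigma=-$.

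### Arrays

An *array on $[m]$* is a sequence $A=(A_1,\dots,A_g)$ of subsets of $[m]=\{1,\dots,m\}$, called *columns*. A semistandard tableau with at most $g$ columns is an array. Put $|A|=\sum|A_a|$, and define the complement $A^*$ by $A^*_a=[m]\setminus A_{g+1-a}$.

For $1\le j<m$, form the *$j$-word* of $A$ by scanning the columns from left to right. Write $j$ for a column containing $j$ but not $j+1$, and write $j+1$ for a column containing $j+1$ but not $j$. Repeatedly cancelling adjacent pairs $(j+1)\,j$ leaves a word $j^{\varphi_j}(j+1)^{\varepsilon_j}$. Define
$$d_j=\varepsilon_j+(\varphi_j\bmod 2),\qquad \operatorname{ch}^+(A)=\frac12\sum_{j=1}^{m-1}(m-j)\,d_j,\qquad \operatorname{ch}^-(A)=\sum_{j=1}^{m-1}(m-j)\Big\lceil\frac{\varphi_j}2\Big\rceil .$$
The function $d_j$ occurs in Watanabe's tableau model for orthogonal groups [Wa].

The *blocks* of $[m]$ are $\{m-1,m\},\{m-3,m-2\},\dots$. If $m$ is odd, the letter $1$ lies in no block. An array is *null* if $d_j=0$ for every block $\{j,j+1\}$.

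We use the orthogonal tableaux of Proctor and the symplectic tableaux of King.

- $\mathrm{Tab}^+_m(\lambda)$ consists of the semistandard tableaux of shape $\lambda$ on $[m]$ whose first two columns together contain at most $j$ entries $\le j$, for every $j$.
- $\mathrm{Tab}^-_m(\lambda)$ consists of the complements $T^*$ of the semistandard tableaux $T$ of shape $\lambda$ on $[m]$ whose entries in row $i$ are at least $2i-1$.

### Moves

Each move $e_0,\dots,e_g$ forms a word of signs, in increasing order of letters. It repeatedly cancels adjacent pairs $+-$ and acts at the rightmost surviving $-$. If there is none, the move does not apply.

| move | sign $+$ | sign $-$ | action |
|---|---|---|---|
| $e_0$ | a letter in neither $A_1$ nor $A_2$ | a letter in both | delete it from both |
| $e_a$, $0<a<g$ | a letter in $A_a\setminus A_{a+1}$ | a letter in $A_{a+1}\setminus A_a$ | move it from $A_{a+1}$ to $A_a$ |
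| $e_g$ | a block contained in $A_g$; also the letter $1$, if $m$ is odd and $1\in A_g$ | a block disjoint from $A_g$ | add the block to $A_g$ |

Put $I_+=\{0,\dots,g-1\}$ and $I_-=\{1,\dots,g\}$. For a null array $A$, let $R_\sigma(A)$ be the result of applying moves $e_i$, $i\in I_\sigma$, for as long as possible. Here $m$ is even if $\sigma=-$. By §3, the process terminates and its result does not depend on the order.

### Orbit closures

A nilpotent orbit $\mathcal O_c$ of $G^\sigma_m$ is determined by the *column* lengths $c=(c_1\ge\dots\ge c_r>0)$ of its Jordan type. The sequence $\bar c=(c_2,\dots,c_r)$ describes an orbit of $G^{-\sigma}_{m-c_1}$ [KP].

Define the set $\mathcal X^\sigma_c$ of *catabolizable* arrays recursively. For $m=0$ it consists of the empty array. For $m>0$, a null array $A$ belongs to $\mathcal X_c^\sigma$ if both of the following hold.

1. The letters $1,\dots,c_1$ occur in no column of $R_\sigma(A)$ if $\sigma=+$, and in every column if $\sigma=-$.
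2. Deleting these letters from $R_\sigma(A)$ and subtracting $c_1$ from the others gives an element of $\mathcal X^{-\sigma}_{\bar c}$.

**Theorem A.** *For every nilpotent orbit $\mathcal O_c$ of $G_m^\sigma$, every $V_\lambda$, and every even $g\ge\max(4,\lambda_1)$,*
$$\sum_{k\ge0}\big[\mathbb C[\overline{\mathcal O_c}]_k:V_\lambda\big]\,t^k=\sum_{T\in \mathrm{Tab}_m^\sigma(\lambda)\cap\mathcal X_c^\sigma}t^{\operatorname{ch}^\sigma(T)}.$$

*Example.* Take the orbit $(3,3)$ of $O_6$, so $c=(2,2,2)$, and let $g=4$. The shapes $(1^2)$ and $(1^4)$ both restrict to the adjoint module of $SO_6$. Their null tableaux avoiding $1,2$ are the columns $\{5,6\}$, $\{3,4,5,6\}$ and $\{3,4\}$, of charges $1,2,3$.

After deleting $1,2$, relabelling and applying $R_-$, the first two become the full array and are accepted. The third becomes the complement of the column $\{3,4\}$ and is rejected at the last step. The result is $t+t^2$, as expected for the subregular orbit of $\mathfrak{so}_6=\mathfrak{sl}_4$.

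### Weight multiplicities

Let $m=2n+1$, and let $T$ be an array without the letter $1$. Apply moves $e_0,\dots,e_g$ until none applies, and let $\operatorname{dep}(T)$ be the number of times $e_g$ was used. By §6, this is finite and independent of the order.

For a partition $\lambda$ with at most $n$ parts, let $\lambda^\dagger$ be obtained by changing the length of its first column to $m-\lambda_1'$.

**Theorem B.** *Let $\lambda,\mu$ be partitions with at most $n$ parts, and let $g\ge\max(4,\lambda_1,\mu_1)$ be even. Then*
$$K^{B_n}_{\lambda\mu}(t)=\sum_T t^{\,N(\mu)-\operatorname{dep}(T)},\qquad N(\mu)=\sum_{a=1}^g\binom{n+1-\mu'_a}{2}.$$
*The sum is over the $T\in\mathrm{Tab}^+_{2n+1}(\lambda)\cup\mathrm{Tab}^+_{2n+1}(\lambda^\dagger)$ without the letter $1$ such that $\varepsilon_{2i}(T)=\mu_i$ and $\varphi_{2i}(T)$ is even for $1\le i\le n$.*

*Example.* For $n=2$, $\lambda=(2,1)$ and $\mu=(1,0)$, the tableaux have rows $34/5$, $34/4$ and $23/3$. They contribute $t$, $t^2$ and $t^3$.

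## 3. Arrays as crystals

### The root system

Write weights of type $A^{(2)}_{2g-1}$ modulo the null root as $(\gamma,\ell)$, where $\ell$ is the level and $\gamma=\sum\gamma_a\eta_a\in\mathbb R^g$. The simple roots are
$$\alpha_0=\eta_1+\eta_2,\qquad\alpha_a=\eta_{a+1}-\eta_a\ \ (0<a<g),\qquad\alpha_g=-2\eta_g .$$
The simple coroots take the values $\gamma_1+\gamma_2$, $\gamma_{a+1}-\gamma_a$ and $\ell/2-\gamma_g$. With $\omega=(\frac12,\dots,\frac12)$ we have $\Lambda_0=(\omega,1)$ and $\Lambda_g=(0,2)$.

The subdiagrams $I_+$ and $I_-$ have types $D_g$ and $C_g$. For the root system of $I_\sigma$, put
$$\Delta_\sigma=\prod_{\alpha>0}(1-y^{-\alpha}),\qquad\pi_\sigma f=\sum_w w(f/\Delta_\sigma).$$
Thus $\pi_\sigma(y^\gamma)$ is an irreducible character when $\gamma$ is dominant. Let $B(\Lambda)$ be the affine highest weight crystal with highest element $u_\Lambda$. We use Kashiwara's tensor product convention.

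To a letter $j$ of an array attach $s_j\in\{\pm\frac12\}^g$, whose $a$-th coordinate is negative exactly when $j\in A_a$. Put
$$\operatorname{wt}A=\sum_js_j=(m/2-|A_a|)_a.$$
The moves indexed by $I_+$ are the crystal operators on the tensor product $s_1\otimes\dots\otimes s_m$ of spin crystals of type $D_g$. They preserve the parity of the number of occurrences of each letter.

Let $S$ be the half-spin crystal containing $\omega$. We identify it with the $I_+$-component of $u_{\Lambda_0}$ in $B(\Lambda_0)$. There, each $s\in S$ is killed by $e_g$, and $f_g$ can be applied once or not at all, according as the last coordinate of $s$ is negative or positive. This is the rule for the letter $1$ in the table.

An array is killed by $e_1,\dots,e_{g-1}$ exactly when it is semistandard. It is killed by $e_0$ exactly when $|A_1\cap[j]|+|A_2\cap[j]|\le j$ for all $j$. For even $m$, it is killed by $e_g$ exactly when $|A_g\cap[2i]|\ge i$ for all $i\le m/2$. Hence the $I_\sigma$-highest arrays are the elements of the sets $\mathrm{Tab}^\sigma_m(\lambda)$. We write $\hat\lambda$ for the weight of those of shape $\lambda$.

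### Properties of the charges

**Lemma 1.**

(a) *Each $d_j$, and hence $\operatorname{ch}^+$, is invariant under $e_i$ for $i\in I_+$.*

(b) *For even $m$, the function $\operatorname{ch}^-$ on null arrays is invariant under $e_i$ for $i\in I_-$.*

(c) *If the letter $j$ occurs $n_j$ times, then $\operatorname{ch}^+(A)-\operatorname{ch}^-(A)=\frac12(|A|-mn_1)$.*

*Proof.* If a move acts at a letter or block, the preceding one does not have sign $+$ and the following one does not have sign $-$.

It follows that for $0<a<g$ the move $e_a$ either leaves the $j$-word unchanged, or inserts or deletes an adjacent pair $(j+1)\,j$. So it preserves $\varepsilon_j$ and $\varphi_j$.

Likewise, $e_0$ can change the contribution of the first two columns only by $jj\leftrightarrow\varnothing$ or by $j\leftrightarrow j+1$. The first change alters $\varphi_j$ by $2$ and fixes $\varepsilon_j$. For the second, let the rest of the word reduce to $j^p(j+1)^q$. With either first letter, $d_j=q+((p+1)\bmod2)$. This proves (a).

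For (b), let $e_g$ act at $\{j,j+1\}$. In a null array, if the larger letter of a block lies in $A_g$, so does the smaller. Therefore $j-1\notin A_g$ and $j+2\in A_g$, whenever these letters exist. The move appends the larger letter to the $(j-1)$-word, removes a final larger letter from the $(j+1)$-word, and changes no other word. No $\varphi_k$ changes.

For (c), use $d_j-2\lceil\varphi_j/2\rceil=\varepsilon_j-\varphi_j=n_{j+1}-n_j$ and sum by parts. ∎

All moves and their inverses preserve $d_j$ when $\{j,j+1\}$ is a block. So the arrays on $[2]$ with $d_1=p$ form a level zero crystal $\mathsf B_p$, for $0\le p\le g$. The null arrays on $[2n]$ form $\mathsf B_0^{\otimes n}$. The null arrays on $[2n+1]$ with $n_1$ even form $S\otimes\mathsf B_0^{\otimes n}$.

**Lemma 2.** *If $b\in B(\Lambda)\otimes\mathsf B_0^{\otimes k}$ is killed by all $e_i$, its component is isomorphic to $B(\operatorname{wt}b)$. Every $I_-$-component of $\mathsf B_0^{\otimes k}$ is an irreducible $C_g$-crystal.*

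*Proof.* Realize $B(\Lambda)$ by Littelmann paths, and represent an element of $\mathsf B_0$ by the path with straight steps $s_1,s_2$. For $i<g$ these steps pair with $\alpha_i^\vee$ to $0$ or $\pm1$. For $i=g$ the two pairings are $(\frac12,\frac12)$, $(-\frac12,-\frac12)$ or $(\frac12,-\frac12)$.

Thus the local minima of all coroot functions are integers, and the root operators act on concatenations by the tensor product rule and our moves. A path killed by all $e_i$ stays in the dominant chamber. By Littelmann's isomorphism theorem [Li] and [K2], it generates the corresponding highest weight crystal.

Reduction modulo the null root identifies no two elements of this crystal. Indeed, if two have the same image, a sequence of moves raising one to the highest element also raises the other to it. The second assertion follows in the same way, using only $I_-$. ∎

### Demazure crystals

Call a finite subset $X$ of a crystal *excellent* if each component meeting $X$ is isomorphic to some $B(\Lambda)$ and meets $X$ in a Demazure crystal. An excellent set is closed under the $e_i$. We use two known facts.

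**(E1)** If $X$ is excellent, so is $u_\Lambda\otimes X$. See [LLM, Proposition 12] and [Jo, Theorem 2.11], and [Na, §4] for the affine statement.

**(E2)** Let $X$ be excellent, and let $\mathcal F_\sigma X$ be the union of the $I_\sigma$-components meeting $X$. Then $\mathcal F_\sigma X$ is excellent. If a function $k$ is constant on these components, then
$$\sum_{b\in\mathcal F_\sigma X}t^{k(b)}y^{\operatorname{wt}b}=\pi_\sigma\sum_{b\in X}t^{k(b)}y^{\operatorname{wt}b}.$$

Here $y^{\operatorname{wt}b}$ records only the part $\gamma$ of the weight. Fact (E2) follows from [K1]. An $i$-string meets a Demazure crystal in nothing, in its top element, or in the whole string, and completing these strings gives another Demazure crystal. Completion therefore acts on the weighted sum by the $i$-th Demazure operator. Apply this along a reduced word for the longest element of the Weyl group of $I_\sigma$.

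## 4. A transfer formula

Integrals over $G_m^\sigma$ mean normalized Haar integrals over a maximal compact subgroup. All irreducible characters $\chi_\lambda$ are real there. Put
$$\Omega(h;y)=\prod_{a=1}^g\det(y_a^{1/2}+y_a^{-1/2}h)=y^{\pm m\omega}\prod_{a=1}^g\det(1+y_a^{\mp1}h).$$
Both choices of sign are valid because $h$ and $h^{-1}$ have the same eigenvalues and $g$ is even. Skew Howe duality for $(O_m,\mathfrak{so}_{2g})$ and $(Sp_m,\mathfrak{sp}_{2g})$ [Ho, §3.8] gives
$$\Omega(h;y)=\sum_{\lambda_1\le g}\chi_\lambda(h)\,\pi_\sigma(y^{\hat\lambda}).\tag2$$
For a class function $f=\sum a_\lambda\chi_\lambda$ we therefore have
$$\Phi_f(y):=\int f(h)\,\Omega(h;y)\,dh=\sum_{\lambda_1\le g}a_\lambda\,\pi_\sigma(y^{\hat\lambda}).\tag3$$

Put $Q_+(z)=\prod_{i\le j}(1-z_iz_j)$ and $Q_-(z)=\prod_{i<j}(1-z_iz_j)$. The next lemma is a form of the known formula for averages of ratios of characteristic polynomials (see [CFZ]). We prove it in the range needed.

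**Lemma 3.** *For variables $z_1,\dots,z_r$ with $r\le m$,*
$$Q_\sigma(z)\int_{G_m^\sigma}\frac{\Omega(h;y)\,dh}{\prod_i\det(1-z_ih)}=\pi_\sigma\Big[y^{\sigma m\omega}\prod_{a,i}(1+z_iy_a^{-\sigma})\Big].$$

*Proof.* Put $x_a=y_a^{-1}$ if $\sigma=+$, and $x_a=y_{g+1-a}$ if $\sigma=-$. Then
$$\Delta_\sigma=Q_{-\sigma}(x)\prod_{a<b}(1-x_b/x_a),\qquad y^{\hat\nu}=\prod_a x_a^{\nu'_a-m/2}.$$
We use the second formula to define $\hat\nu$ for every partition $\nu$ with $\nu_1\le g$.

In infinitely many variables, define $\psi_\nu$ by the Schur expansion
$$Q_\sigma(z)\prod_i\det(1-z_ih)^{-1}=\sum_\nu\psi_\nu(h)s_\nu(z).$$
The involution $s_\nu\mapsto s_{\nu'}$ exchanges $Q_+$ and $Q_-$ [Ma, I.5, Example 5]. Hence
$$Q_{-\sigma}(x)\prod_a\det(1+x_ah)=\sum_\nu\psi_\nu(h)s_{\nu'}(x).$$
For $\nu_1\le g$, it follows that $\psi_\nu$ is the coefficient of $y^{\hat\nu}$ in $\Delta_\sigma\Omega$. By (2), $\psi_\nu=\operatorname{sgn}(w)\chi_\lambda$ if $\hat\nu+\rho=w(\hat\lambda+\rho)$, and $\psi_\nu=0$ if no such $w,\lambda$ exist.

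Suppose $\nu'_1\le m$. In the coordinates given by the exponents of the $x_a^{-1}$, the vector $\hat\nu+\rho$ is $(m/2-\nu'_a+\rho_a)_a$. Here $\rho_a=a-1$ for $\sigma=+$ and $\rho_a=a$ for $\sigma=-$. Its entries increase and lie in $[-m/2,\ m/2+\rho_g]$. The Weyl group acts by signed permutations, so if this vector is regular it is conjugate to some $\hat\lambda+\rho$. Consequently
$$\int\psi_\nu\,\Omega\,dh=\pi_\sigma(y^{\hat\nu})\qquad(\nu_1\le g).$$

If $\nu_1>g$, apply the same description of $\psi_\nu$ with an even integer at least $\nu_1$ in place of $g$. The entries with $a>\nu_1$ equal $m/2+\rho_a$. All others have absolute value less than $m/2+\rho_{\nu_1}$. So $\psi_\nu$ is zero or $\pm\chi_\lambda$ with $\lambda_1=\nu_1>g$, and $\int\psi_\nu\Omega\,dh=0$.

Only partitions with $\nu_1'\le r\le m$ contribute to the left side of the lemma, which is therefore $\sum_{\nu_1\le g}s_\nu(z)\pi_\sigma(y^{\hat\nu})$. The dual Cauchy identity gives the same value for the right side, because $\pi_\sigma[y^{\sigma m\omega}s_{\nu'}(x)]=\pi_\sigma(y^{\hat\nu})$. ∎

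For $m'\le m$ and a class function $f$ on $G_{m'}^{-\sigma}$, define a class function on $G_m^\sigma$ by
$$(\Theta f)(h)=\int_{G_{m'}^{-\sigma}}f(h')\,\frac{\det(1-t\operatorname{Ad}h')}{\det(1-t^{1/2}h\otimes h')}\,dh'.$$
If the $z_i$ are the eigenvalues of $t^{1/2}h'$, the numerator is $Q_\sigma(z)$. Interchanging the integrals and applying Lemma 3 gives the **transfer formula**
$$\Phi_{\Theta f}(y)=t^{gm'/4}\,\pi_\sigma\Big[y^{\sigma(m-m')\omega}\,\Phi_f(t^{-\sigma/2}y)\Big].\tag4$$

## 5. Proof of Theorem A

We show that both sides satisfy the same recursion. Put $m'=m-c_1$.

### The orbit side

Let $U_0,U_1,\dots$ have dimensions $m,\ m-c_1,\ m-c_1-c_2,\dots$, with forms that are alternately of type $\sigma$ and $-\sigma$. Let $L$ be the product of the isometry groups of $U_1,U_2,\dots$. Let $Z$ be the zero fibre of the moment map of $L$ on $\bigoplus\operatorname{Hom}(U_i,U_{i+1})$.

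Kraft and Procesi proved that $Z$ is a reduced complete intersection with respect to the moment map equations, and that $\mathbb C[Z]^L=\mathbb C[\overline{\mathcal O_c}]$ ([KP, §5]; see also [Br]). The quotient map is quadratic.

Let $P_c$ be the graded character of $\mathbb C[\overline{\mathcal O_c}]$. The Koszul resolution of $\mathbb C[Z]$, integrated over $L$ one factor at a time, gives $P_c=\Theta P_{\bar c}$. So $\Phi_{P_c}$ is obtained from $\Phi_{P_{\bar c}}$ by (4).

### The array side

For a null array $A$ on $[m]$, define
$$\iota^-_\ell(A)=u_{\ell\Lambda_0}\otimes A\quad(m\text{ even}),\qquad\iota^+_\ell(A)=u_{\lfloor\ell/2\rfloor\Lambda_g}\otimes A\quad(\ell\equiv m\bmod2).$$
For odd $m$ we require $n_1$ to be even, and we regard the first letter as an element of $S\subset B(\Lambda_0)$. Every element of $\mathcal X_c^+$ has $n_1$ even, since $R_+$ preserves this parity.

For $A\in\mathcal X^{-\sigma}_{\bar c}$, form $p(A)$ by adding $c_1$ to all letters and then placing $1,\dots,c_1$ in no column if $\sigma=+$, or in every column if $\sigma=-$.

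If $\sigma=+$, then $m'$ is even, so $p(A)$ is null. Also $\varphi_j(p(A))=0$ for $j\le c_1$. If $\sigma=-$, then $d_j(p(A))=0$ for $j\le c_1$, because $g$ and $n_1(A)$ are even. So again $p(A)$ is null. In both cases $\operatorname{ch}^{-\sigma}(p(A))=\operatorname{ch}^{-\sigma}(A)$. Lemma 1(c) now gives
$$\operatorname{ch}^\sigma(p(A))=\operatorname{ch}^{-\sigma}(A)+\frac{gm'}4-\frac\sigma2\sum_a(\operatorname{wt}A)_a,\qquad\operatorname{wt}p(A)=\sigma c_1\omega+\operatorname{wt}A.\tag5$$

**Lemma 4.** *The map $\iota^\sigma_{c_1}(p(A))\mapsto\iota^{-\sigma}_{c_1}(A)$ extends to an isomorphism between the unions of the components containing these elements.*

*Proof.* The parity conditions in the definition of $\iota^\pm_{c_1}$ hold because symplectic spaces have even dimension. Put $k=\lfloor c_1/2\rfloor$.

If $\sigma=+$, the initial factors of $\iota^+_{c_1}(p(A))$ are $u_{k\Lambda_g}$ followed by $c_1$ letters $\omega$. If $\sigma=-$ and $c_1$ is even, they are $u_{c_1\Lambda_0}$ followed by $c_1$ letters $-\omega$. The sign rule shows that these initial elements are killed by all $e_i$. Their weights are $c_1\Lambda_0$ and $k\Lambda_g$, respectively. Apply Lemma 2 and tensor with the remaining blocks.

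If $\sigma=-$ and $c_1$ is odd, include the first letter $s\in S$ of $A$ among the initial factors. They become
$$b(s)=u_{c_1\Lambda_0}\otimes(-\omega,-\omega)^{\otimes k}\otimes(-\omega,s).$$
The element $b(\omega)$ is killed by all $e_i$ and has weight $k\Lambda_g+\Lambda_0$. Lemma 2 identifies it with $u_{k\Lambda_g}\otimes u_{\Lambda_0}$. For $i\in I_+$ all signs preceding $s$ cancel, so $f_i$ acts on $b(s)$ through $s$ alone. Hence $b(s)$ corresponds to $u_{k\Lambda_g}\otimes s$ for every $s\in S$. Again tensor with the remaining blocks. ∎

**Lemma 5.** *The set $\iota_\ell^\sigma(\mathcal X_c^\sigma)$ is excellent for all $\ell\ge c_1$ for which it is defined. Moreover, $F^\sigma_c(y)=\sum_{A\in\mathcal X_c^\sigma}t^{\operatorname{ch}^\sigma(A)}y^{\operatorname{wt}A}$ satisfies*
$$F^\sigma_c(y)=t^{gm'/4}\,\pi_\sigma\big[y^{\sigma c_1\omega}F^{-\sigma}_{\bar c}(t^{-\sigma/2}y)\big].\tag6$$

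*Proof.* Use induction on the length of $c$. For empty $c$ the set is a single highest weight element.

Since $c_1\ge c_2$, the set $\iota_{c_1}^{-\sigma}(\mathcal X_{\bar c}^{-\sigma})$ is excellent. By Lemma 4, so is
$$X=\iota_{c_1}^\sigma\big(p(\mathcal X_{\bar c}^{-\sigma})\big).$$
As $X$ is closed under the $e_i$, an $I_\sigma$-component meets $X$ exactly when its highest element lies in $X$. The map $\iota^\sigma_{c_1}$ commutes with the operators indexed by $I_\sigma$. So the definition of catabolizability says precisely that
$$\iota^\sigma_{c_1}(\mathcal X_c^\sigma)=\mathcal F_\sigma X.$$
This set is excellent by (E2), and (E1) handles larger $\ell$. By Lemma 1, $\operatorname{ch}^\sigma$ is constant on $I_\sigma$-components. Thus (E2) and (5) give (6). ∎

Recursions (4) and (6) agree, and both start from $1$ when $m=0$. Hence $F_c^\sigma=\Phi_{P_c}$. Splitting $\mathcal X_c^\sigma$ into its $I_\sigma$-components gives
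$$F_c^\sigma=\sum_\lambda\ \sum_{T\in\mathrm{Tab}_m^\sigma(\lambda)\cap\mathcal X_c^\sigma}t^{\operatorname{ch}^\sigma(T)}\,\pi_\sigma(y^{\hat\lambda}).$$
Comparison with (3) proves Theorem A. ∎

## 6. Proof of Theorem B

For $Sp_{2n}$ and $SO_{2n+1}$, let $H^C_\mu$ and $H^B_\mu$ denote the series
$$H_\mu=\sum_\lambda K_{\lambda\mu}(t)\chi_\lambda=\sum_{w\in W}w\Big(\frac{x^\mu}{\prod_{\alpha>0}(1-x^{-\alpha})(1-tx^\alpha)}\Big).\tag7$$
In this section $\Theta$ goes from $Sp_{2n}$ to $O_{2n+1}$.

### From type $C$ to type $B$

**Lemma 6.** *The restriction of $\Theta H_\mu^C$ to $SO_{2n+1}$ is $t^{|\mu|/2}H^B_\mu$.*

*Proof.* Take $0<t<1$ and put $\tau=t^{1/2}$. Let $h$ have distinct eigenvalues $E=\{1,v_1^{\pm1},\dots,v_n^{\pm1}\}$ on the unit circle. Weyl's integration formula and (7) give
$$\Theta H_\mu^C(h)=(1-t)^n\oint\frac{x^\mu\prod_{\alpha>0}(1-x^\alpha)(1-tx^{-\alpha})}{\prod_i\prod_{v\in E}(1-\tau vx_i)(1-\tau v/x_i)}\prod_i\frac{dx_i}{2\pi\sqrt{-1}\,x_i},$$
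where $\alpha$ runs over the positive roots of $C_n$.

The numerator is a Laurent polynomial in which every exponent of $x_i$ is at least $-2n$. The reciprocal of the denominator vanishes to order $2n+1$ at $x_i=0$. So there is no pole at zero, and the poles inside the contours are at $x_i=\tau u_i$ with $u_i\in E$.

The numerator vanishes there if some $u_i=1$, or if $u_i=u_j^{\pm1}$ for some $i\ne j$. Thus only the signed permutations $u$ of $v$ contribute.

At $u=v$ the numerator, including the factor $(1-t)^n$, is $\tau^{|\mu|}v^\mu$ times
$$\prod_i(1-t)(1-tv_i^2)(1-v_i^{-2})\prod_{i<j}(1-\tfrac{v_i}{v_j})(1-t\tfrac{v_j}{v_i})(1-tv_iv_j)(1-\tfrac1{v_iv_j}).$$
The non-vanishing factors of the denominator are
$$\prod_i(1-t)(1-tv_i)(1-tv_i^2)(1-v_i^{-1})(1-v_i^{-2})$$
and
$$\prod_{i<j}(1-\tfrac{v_i}{v_j})(1-\tfrac{v_j}{v_i})(1-t\tfrac{v_i}{v_j})(1-t\tfrac{v_j}{v_i})(1-tv_iv_j)^2(1-\tfrac1{v_iv_j})^2.$$
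The quotient is $\tau^{|\mu|}v^\mu/\prod(1-v^{-\alpha})(1-tv^\alpha)$, with the product now over the positive roots of $B_n$. Summing over signed permutations and using (7) proves the lemma. ∎

### Blocks are Kirillov–Reshetikhin crystals

Let $B^{k,1}$ be the column Kirillov–Reshetikhin crystal of type $A^{(2)}_{2g-1}$, with $B^{0,1}$ trivial. It is the crystal base of a finite-dimensional module. As a $C_g$-crystal it is the sum of the fundamental crystals of heights $k,k-2,\dots$ [FOS]. So its character is that of $\bigwedge^k\mathbb C^{2g}$.

**Lemma 7.** *There is a weight-preserving map $\kappa:\mathsf B_p\to B^{g-p,1}$ commuting with all $e_i$ and $f_i$. It restricts to a bijection on $\{b:\varepsilon_1(b)=p,\ \varphi_1(b)\text{ even}\}$.*

*Proof.* Put $k=g-p$. The $I_+$-highest elements of $\mathsf B_p$ are orthogonal tableaux on two letters. For $p=0$ they are the empty tableau and the column $\{1,2\}$. Their weights are the two highest weights of the $D_g$-module $\bigwedge^g\mathbb C^{2g}$. For $p>0$ they are the rows $2^p$ and $1\,2^{p-1}$. Both have the highest weight of the irreducible module $\bigwedge^k\mathbb C^{2g}$.

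So there is a unique morphism $\kappa$ of $D_g$-crystals that is an isomorphism on each component. It is bijective for $p=0$ and two-to-one otherwise.

In both crystals every weight has $\gamma_g\in\{0,\pm1\}$. Hence $e_g$ is a bijection from the part with $\gamma_g=1$ to the part with $\gamma_g=-1$, and it vanishes elsewhere. It commutes with the operators indexed by $0,\dots,g-2$. For these operators, the part of $B^{k,1}$ with $\gamma_g=-1$ is the crystal of the multiplicity-free $D_{g-1}$-module $\bigwedge^{k-1}\mathbb C^{2g-2}$. The two morphisms $\kappa e_g$ and $e_g\kappa$ into it must therefore agree. The claim for $f_g$ follows.

Let $p>0$. A tableau on two letters is determined by its shape and $\varepsilon_1$, and $d_1=p$ forces $\varepsilon_1\in\{p,p-1\}$. So a fibre of $\kappa$ consisting of tableaux has exactly one element with $\varepsilon_1=p$. Every fibre is carried to such a fibre by moves $e_1,\dots,e_{g-1}$, which preserve $\varepsilon_1$. This proves the last assertion. ∎

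### Completion of the proof

Put $\mathbf B=B^{g-\mu_1,1}\otimes\dots\otimes B^{g-\mu_n,1}$. We use two known results.

**(K1)** [FSS, ST] The crystal $B(\Lambda_0)\otimes\mathbf B$ is isomorphic to $B(\Lambda_0)$ or $B(\Lambda_1)$, and $u_{\Lambda_0}\otimes\mathbf B$ is a Demazure crystal in it. If $b_\circ\in\mathbf B$ is the element of extremal weight $(n-\mu'_a)_a$, then $u_{\Lambda_0}\otimes b_\circ$ lies in the Weyl group orbit of the highest element.

Let $k_i$ count the $i$-arrows on any path from the highest element to a given element. For $b\in\mathbf B$, write $k_i(b)$ for $k_i(u_{\Lambda_0}\otimes b)$.

**(K2)** We have
$$\Phi_{H_\mu^C}(y)=\sum_{b\in\mathbf B}t^{k_0(b_\circ)-k_0(b)}y^{\operatorname{wt}b}.$$

This is the type $C$ duality of [GILL], with energy expressed as affine degree by [ST]. Both sides equal the Koornwinder polynomial of highest weight conjugate to $\operatorname{wt}b_\circ$, with Macdonald parameters $(t,0)$ and Askey–Wilson parameters $(t^{1/2},-t^{1/2},0,0)$. For the left side this is Mimachi's dual Cauchy identity [Mi], and for the right side it is Ion's theorem [I2].

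By Lemma 7, applying $\kappa$ to each block turns our moves into the crystal operators on $S\otimes\mathbf B$. Statement (K1) holds for any order of the factors. So $\operatorname{dep}$ is well defined and equals $k_g$.

We next show that $k_g(b_\circ)=N(\mu)$. At level one, the reflection indexed by $g$ replaces $\gamma_g$ by $1-\gamma_g$ and adds $\frac12-\gamma_g$ to $k_g$. Hence $\sum\gamma_a^2-2k_g$ is constant on Weyl group orbits. Its value at the highest element is $g/4$. Therefore
$$k_g(b_\circ)=\frac12\sum_a\Big(\big(n-\mu'_a+\tfrac12\big)^2-\tfrac14\Big)=N(\mu).$$

The sum $\sum\gamma_a$ increases by $2$ under $e_0$, decreases by $2$ under $e_g$, and is otherwise unchanged. It equals $gn-|\mu|$ at $b_\circ$. Thus
$$k_0(b_\circ)-k_0(b)+\frac{gn}2-\frac12\sum_a(\operatorname{wt}b)_a=\frac{|\mu|}2+N(\mu)-k_g(b).$$

Insert (K2) into the transfer formula (4), use this identity, and apply (E2). We obtain
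$$t^{-|\mu|/2}\,\Phi_{\Theta H_\mu^C}=\pi_+\sum_{b\in u_{\Lambda_0}\otimes\mathbf B}t^{N(\mu)-k_g(b)}y^{\operatorname{wt}b}=\sum_{b\in S\otimes\mathbf B}t^{N(\mu)-k_g(b)}y^{\operatorname{wt}b}.$$
Here $\mathcal F_+(u_{\Lambda_0}\otimes\mathbf B)=S\otimes\mathbf B$, because every $I_+$-highest element of $S\otimes\mathbf B$ has first factor $u_{\Lambda_0}$.

By Lemma 7, these highest elements correspond bijectively to the orthogonal tableaux without the letter $1$ that have $\varepsilon_{2i}=\mu_i$ and $\varphi_{2i}$ even. By (3), for $\nu_1\le g$ the coefficient of $\chi_\nu$ in $t^{-|\mu|/2}\Theta H_\mu^C$ is the sum of $t^{N(\mu)-\operatorname{dep}(T)}$ over such tableaux of shape $\nu$.

The irreducible $O_{2n+1}$-modules restricting to the $SO_{2n+1}$-module of highest weight $\lambda$ are $V_\lambda$ and $V_{\lambda^\dagger}$. Lemma 6 now proves Theorem B. ∎

## 7. Earlier formulas as special cases

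### Generalized exponents

For $c=(1^m)$, catabolizability is automatic for null arrays if $\sigma=-$. If $\sigma=+$, it means only that $n_1$ is even. Both claims follow by induction from two observations.

- An orthogonal tableau has $n_1\le1$.
- If $T^*\in\mathrm{Tab}_m^-(\lambda)$ is null, then $T$ contains no $1$ and an even number of $2$'s. Indeed, these letters lie in the first row, $\varphi_1(T)=0$, and $\varepsilon_1(T)$ is even.

Since $\varphi_j(T^*)=\varepsilon_j(T)$, Theorem A for the regular orbit of $Sp_m$ is the sum over King tableaux $T$ with $T^*$ null, weighted by $\sum_j(m-j)\lceil\varepsilon_j(T)/2\rceil$. This is the formula of [LL].

For the regular orbit of $O_m$ we have $c=(1^m)$ or $(2,1^{m-2})$. The sum then runs over all null orthogonal tableaux avoiding $1,\dots,c_1$. This gives closed formulas for the generalized exponents computed in [JK].

### Ion's formula

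Take $\mu=(1^n)$ and $|\lambda|=n$ in Theorem B. Since $|\lambda|=|\mu|$, only the roots and Weyl group elements of $A_{n-1}$ contribute to $K^{B_n}_{\lambda\mu}$. So it is the left side of (1). The tableaux in Theorem B are the standard tableaux on the letters $3,5,\dots,2n+1$. We check that $N(\mu)-\operatorname{dep}(T)=\operatorname{ht}(T)$.

Let $H$ be the local energy function on $B^{g-1,1}\otimes B^{g-1,1}$ [KMN]. It changes by $+1$ or $-1$ when $e_0$ acts on the right or left factor, and is fixed by the other $e_i$. Then
$$H'(b\otimes b')=H(b\otimes b')+\frac12\sum_a(\operatorname{wt}b-\operatorname{wt}b')_a$$
has the same property with $e_g$ in place of $e_0$. Consider on $S\otimes\mathbf B$ the function
$$s\otimes b_1\otimes\dots\otimes b_n\ \longmapsto\ -n\,k_g(s\otimes b_1)+\sum_{i=1}^{n-1}(n-i)H'(b_i\otimes b_{i+1}).$$
It increases by one under $e_g$ and is fixed by the other moves. It therefore equals $-k_g$ up to a constant.

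For a standard tableau, $s\otimes b_1$ is always the same element. The component of $b_i\otimes b_{i+1}$ under the operators indexed by $1,\dots,g-1$ depends only on whether $i$ is a descent. Hence
$$N(\mu)-\operatorname{dep}(T)=\alpha+\beta\operatorname{ht}(T),$$
where $\beta$ does not depend on $n$. The value $K_{\mu\mu}=1$ gives $\alpha=0$, and $K_{(2),(1,1)}=t$ gives $\beta=1$. Thus Theorem B specializes to (1) term by term.
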